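\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
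\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}

\title{Integral HOMFLY classes in the cohomology of spaces of long knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Conway, Jones and HOMFLY weight systems, and their colored versions, come from integral cohomology classes of the space of long knots in $\R^n$ for every odd $n\ge5$. This verifies Vassiliev's integral collapse conjecture for these weight systems, in all orders and at all primes. The classes lift to complex cobordism. They arise from an $E_{n-1}$-monoidal analogue of the tower of Hecke algebras, which we construct by deforming the category of finite sets over $MU$, where all the obstructions vanish for reasons of parity.
\end{abstract}

\maketitle

\section{Introduction}

This paper constructs quantum invariants, with integer values, for families of knots in high-dimensional Euclidean spaces. Let $K_n$ be the space of long knots in $\R^n$, with $n\ge5$ odd. A chord diagram $D$ with $w$ chords determines a class
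\[ z_D\in H_{w(n-3)}(K_n;\Z), \]
obtained by resolving the double points of a singular knot in all possible directions. The values of a cohomology class on the $z_D$ form a \emph{weight system}, just as do the top values of a finite type invariant of classical knots. Let us call an integer-valued weight system \emph{integrable over $\Z$} if it arises in this way from an integral class.

The weight systems form the edge of Vassiliev's spectral sequence for $H^*(K_n)$, and the integrable ones are the permanent cycles. Vassiliev conjectured that the filtration underlying his spectral sequence splits, so that the spectral sequence collapses for all coefficients (see \cite{Va,Tu}). In particular, every weight system should be integrable over $\Z$. This is known after multiplying by a constant that grows with $w$. The first case to consider is that of the weight systems of the classical knot polynomials, and we settle it.

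In Section~\ref{sec:chords} we recall the universal weight system $W_k$ of the $k$-th tensor power of the standard representation of $\gl_N$, and its framing independent version $W'_k$. Both take values in the group ring $\Z[N][\Sigma_k]$. The first belongs with the space $\Kb_n$ of long knots modulo immersions, in which $z_D$ has a canonical lift $\bar z_D$. We prove the following theorem in Section~\ref{sec:classes}.

\begin{theorem}\label{thm:main}
Let $n\ge5$ be odd and let $k,w\ge1$. There are classes
\[
h\in H^{w(n-3)}(K_n;\Z)\otimes\Z[N][\Sigma_k],\qquad
\bar h\in H^{w(n-3)}(\Kb_n;\Z)\otimes\Z[N][\Sigma_k]
\]
such that $\langle h,z_D\rangle=W'_k(D)$ and $\langle\bar h,\bar z_D\rangle=W_k(D)$ for every diagram $D$ with $w$ chords. All the coefficients of $h$ and $\bar h$ lift to complex cobordism.
\end{theorem}

It follows that the Conway, Jones and HOMFLY weight systems are integrable over $\Z$, as is the weight system of each irreducible polynomial representation of each $\gl_N$. It also follows that every $\bar z_D$ generates an infinite cyclic direct summand of the homology of $\Kb_n$.

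For classical knots, the HOMFLY polynomial comes from the Hecke algebras, which together form a braided monoidal deformation of the linearized groupoid $\Fin$ of finite sets. For knots in $\R^{m+1}$ we need an $E_m$-monoidal deformation, with a parameter $\hbar$ of degree $m-2$. We build one over $E_\infty$ ring spectra $R_w$ with $\pi_*R_w=MU_*[\hbar]/\hbar^{w+1}$. An object $V$ of such a category has an \emph{infinitesimal braiding} $t_V\in\pi_{m-2}\End(V\otimes V)$, and the role of the Hecke relation is played by the equation $t_V=\hbar\tau$, where $\tau$ is the transposition. Sections~\ref{sec:def}--\ref{sec:hecke} establish the following result.

\begin{theorem}\label{thm:hecke}
Let $m\ge4$ be even. There are $R_w$-linear $E_m$-monoidal $\infty$-categories $\cH_w$ for $w\ge0$, with $\cH_0=MU[\Fin]$ and $R_{w-1}\otimes_{R_w}\cH_w\simeq\cH_{w-1}$, in which the object $V$ lifting the one point set satisfies $t_V=\hbar\tau$.
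\end{theorem}

To pass from braids to knots we need duals. Let $\Cob$ be the $\infty$-category of oriented one-dimensional cobordisms. In Section~\ref{sec:cob} we show that duals can be adjoined at no cost.

\begin{theorem}\label{thm:cob}
Every $E_m$-monoidal deformation of $MU[\Fin]$ over $R_w$ extends to a deformation of the functor $MU[\Fin]\to MU[\Cob]$, and the space of extensions is contractible.
\end{theorem}

Complex cobordism is essential to our method, even for the statement about ordinary cohomology. The obstructions to Theorem~\ref{thm:hecke} lie in the odd degree cohomology of the centralizers of elements of symmetric groups. With integer coefficients these groups are usually nonzero, and with $MU$ coefficients they vanish. We therefore work over $MU$ and reduce to $\Z$ only at the end. The argument relies on the special structure of $\Fin$ and on the parity of $m$. It does not treat arbitrary weight systems, for which the conjecture remains open, or even $n$, where the relations among the $z_D$ carry different signs.

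The integration problem was first solved over $\R$, by Cattaneo, Cotta-Ramusino and Longoni \cite{CCL}, and the rational collapse of the whole spectral sequence was proved by Lambrechts, Turchin and Voli\'c \cite{LTV}. The results closest to ours are those of Koytcheff and of Boavida de Brito and Horel. Koytcheff \cite{Ko} realizes multiples of the classes of \cite{CCL} integrally; for odd $n$ the multiplier is $e!\,2^{e-1}$, where $e$ bounds the number of edges in the graphs involved. Boavida de Brito and Horel \cite{BH} show that the $p$-adic differentials in Sinha's form of the spectral sequence have length congruent to $1$ modulo $(n-1)(p-1)$, which disposes of the primes that are large compared with $w$. At small primes the formality used in \cite{LTV} is not available, and in low ambient dimensions there are known failures of formality and of collapse \cite{Sa,MS}.

Several ideas in the proof come from elsewhere. Ayala and Francis \cite{AF} prove the tangle hypothesis, and point out that it turns rigid $E_m$-monoidal categories into cohomology classes of spaces of links; see \cite{CFG} for the case of Chern--Simons theory. For deformations of $E_m$-monoidal categories over a field, see \cite{CPTVV,Ch}. Honda, Krutowski, Tian and Yuan \cite{HKTY} use string topology to construct graded $A_\infty$ analogues of Hecke algebras for closed manifolds of any dimension; we have not compared them with ours. The use of evenness to remove obstructions to $E_m$-structures follows Chadwick and Mandell \cite{CM} and Hahn and Wilson \cite{HW}.

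We proceed in the following order. Section~\ref{sec:chords} defines the cycles and the weight systems and compares $z_D$ with $\bar z_D$. Section~\ref{sec:def} sets up the obstruction theory. Section~\ref{sec:cells} determines the $E_m$-cells of $\Fin$ and records the evenness that we need. Sections~\ref{sec:hecke} and~\ref{sec:cob} prove Theorems~\ref{thm:hecke} and~\ref{thm:cob}, and Section~\ref{sec:classes} deduces Theorem~\ref{thm:main}.

\section{Chord Diagrams and Resolution Cycles}\label{sec:chords}

Throughout the paper $n\ge5$ is odd, and we put
\[ m=n-1,\qquad d=n-3. \]
Both are even, and $d\ge2$. We let $\Kb_n$ be the homotopy fiber of the Gauss map $K_n\to\Omega S^{n-1}$. The spaces $K_n$ and $\Kb_n$ are connected, and are monoids up to homotopy under concatenation. A {\bf chord diagram} of order $w$ is a partition into pairs, called chords, of $2w$ points of the oriented line, up to isotopy. For a set $S$ of chords of $D$, we write $D\setminus S$ for the diagram with these chords removed. We write $\Theta$ for the diagram of order one.

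\begin{construction}\label{con:cycles}
Given $D$ of order $w$, choose a long immersion of $\R$ in $\R^n$ whose only self-intersections are double points at the chords of $D$, with linearly independent tangents. At each double point, push the second branch a small distance in a direction orthogonal to both tangents. The directions form a sphere $S^d$, oriented by the ordered pair of tangents. Since $n$ is odd, exchanging the branches does not change this oriented family. We obtain a map
\[ f_D\colon (S^d)^w\to K_n. \]
It extends to a family of immersions over a product of discs. A nullhomotopy of the Gauss map of the extended family gives a lift $\bar f_D\colon(S^d)^w\to\Kb_n$. By general position, and since $\Omega^2S^{n-1}$ is connected, the homotopy classes of these maps depend only on $D$. We define $z_D$ and $\bar z_D$ to be the images of the fundamental class.
\end{construction}

Note that fixing the coordinates indexed by $S$ restricts $\bar f_D$ to $\bar f_{D\setminus S}$.

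\begin{definition}\label{def:weights}
Replace the line of $D$ by $k$ parallel lines, and choose one of them for each of the $2w$ ends of chords. For each chord, cut the lines at its two ends, and join the incoming piece at each end to the outgoing piece at the other. The result consists of $k$ arcs, which define a permutation $\sigma\in\Sigma_k$, and some number $c$ of circles. We let $W_k(D)$ be the sum of $N^c\sigma$ over all $k^{2w}$ choices. It is a central element of $\Z[N][\Sigma_k]$. We put
\[ W'_k(D)=\sum_S W_k(D\setminus S)\,\bigl(-W_k(\Theta)\bigr)^{|S|}, \]
where $S$ runs over all sets of chords of $D$.
\end{definition}

\begin{example}
We have $W_1(D)=N^{c}$ for a single exponent $c=c(D)$. Up to the usual normalizations, $W'_1$ is the HOMFLY weight system, and it specializes to the Conway and Jones weight systems at $N=0$ and $N=2$. For a positive integer $N$, the element $W_k(D)$ acts on $(\mathbb C^N)^{\otimes k}$ as the central element of $U(\gl_N)$ associated with $D$; see \cite{BN,CDM}. Class sums act by integers on the irreducible representations of $\Sigma_k$. Hence the scalar by which $W_k(D)$ acts on a given irreducible $\gl_N$-summand is a fixed integral combination of the coefficients of $W_k(D)$, and likewise for $W'_k$.
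\end{example}

The Gauss map is nullhomotopic \cite{Si}, so the projection $\Kb_n\to K_n$ has a section $s$. The next proposition will let us deduce the statement about $K_n$ from the one about $\Kb_n$.

\begin{proposition}\label{prop:deframe}
In the Pontryagin ring $H_*(\Kb_n;\Q)$,
\[ s_*z_D=\sum_S \bar z_{D\setminus S}\,(-\bar z_\Theta)^{|S|}. \]
\end{proposition}

\begin{proof}
Let $G=\Omega^2S^{n-1}$ be the fiber of $\Kb_n$ over the trivial knot. The map $K_n\times G\to\Kb_n$ sending $(x,g)$ to $s(x)g$ is an isomorphism on homotopy groups. Hence $\bar f_D$ is homotopic to the product of $sf_D$ and some map $g\colon(S^d)^w\to G$. Let $g_S\in H_{|S|d}(G;\Q)$ be the image of the fundamental class of the factors indexed by $S$. Applying the diagonal to the fundamental class gives
\[ \bar z_D=\sum_S s_*z_{D\setminus S}\cdot g_S, \]
and the corresponding formula holds for each subdiagram.

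The rational homotopy of $G$ has one generator in degree $d$ and one in degree $2d+1$. So $H^{\mathrm{even}}(G;\Q)$ is polynomial on a primitive class $\xi$ of degree $d$. The class $\xi^{|S|}$ takes the value $|S|!\prod_{i\in S}\langle\xi,g_{\{i\}}\rangle$ both on $g_S$ and on $\prod_{i\in S}g_{\{i\}}$, and so these are equal. Since $K_n$ is $(2n-7)$-connected \cite{Bu}, we have $z_\Theta=0$, and the formula for a subdiagram of order one shows that each $g_{\{i\}}$ maps to $\bar z_\Theta$. Thus
\[ \bar z_D=\sum_S s_*z_{D\setminus S}\cdot\bar z_\Theta^{|S|} \]
for all $D$. Inclusion--exclusion gives the stated formula.
\end{proof}

\section{Deformations of Linear $E_m$-Monoidal Categories}\label{sec:def}

From now on we work with $\infty$-categories, and all limits and colimits are homotopy invariant. In this section we define our coefficient rings and reduce the existence of deformations to the connectivity of certain mapping spaces.

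A {\bf test algebra} is a connective $E_\infty$ $MU$-algebra $R$ with an augmentation $R\to MU$ that is an isomorphism on $\pi_0$. The first examples are the trivial square-zero extensions $S_j=MU\oplus\Sigma^jMU$ for $j\ge1$. They satisfy
\begin{equation}\label{eq:S}
S_j\simeq MU\times_{S_{j+1}}MU.
\end{equation}

\begin{construction}
The Thom spectrum over $\Z\times BU$ is a graded $E_\infty$ $MU$-algebra whose $i$-th piece is $\Sigma^{2i}MU$. Restricting to the nonnegative multiples of $d/2$ gives a graded $E_\infty$ $MU$-algebra with $\Sigma^{id}MU$ in grading $i\ge0$. We let $R_w$ be its truncation to gradings at most $w$, and we let $\hbar\in\pi_dR_w$ be the generator in grading one. Thus $R_0=MU$ and $R_1=S_d$.

For $w\ge1$, truncate $R_{w-1}\otimes_{R_w}MU$ to gradings at most $w$. The result is $MU$ in grading $0$, is $\Sigma^{wd+1}MU$ in grading $w$, and is zero otherwise. Its augmentation ideal lies in a single positive grading and so supports no operations, and the algebra is therefore $S_{wd+1}$. Checking one grading at a time, we find
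\begin{equation}\label{eq:R}
R_w\simeq R_{w-1}\times_{S_{wd+1}}MU.
\end{equation}
\end{construction}

For a test algebra $R$, let $\Cat_R$ be the symmetric monoidal $\infty$-category of small $\infty$-categories enriched in connective $R$-modules \cite{GH}. Base change is symmetric monoidal. So is the linearization $\cC\mapsto MU[\cC]$, which applies $MU\wedge(-)_+$ to mapping spaces and is left adjoint to the passage to underlying $\infty$-categories.

Base change along a map of test algebras preserves the lowest homotopy group of a bounded below module. It therefore leaves homotopy categories unchanged and detects equivalences in $\Cat_R$.

\begin{lemma}\label{lem:glue}
For a cartesian square of test algebras $R=R'\times_{R'''}R''$, base change is an equivalence
\[ \Cat_R\to\Cat_{R'}\times_{\Cat_{R'''}}\Cat_{R''}. \]
\end{lemma}

\begin{proof}
Since the ring maps are surjective on $\pi_0$, the corresponding statement holds for connective modules \cite[Theorem 16.2.0.2]{SAG}. The functor in the lemma has a right adjoint, which sends a compatible triple to the fiber product $\cC=\cC'\times_{\cC'''}\cC''$. The mapping objects of $\cC$ are the fiber products of those of the three categories. By the statement for modules, the counits $R'\otimes_R\cC\to\cC'$ and $R''\otimes_R\cC\to\cC''$ are fully faithful. They are essentially surjective because $\cC'\to\cC'''$ and $\cC''\to\cC'''$ are. So the counit is an equivalence. Since the left adjoint detects equivalences, so is the unit.
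\end{proof}

\begin{definition}
Let $\cC$ be an $E_m$-algebra in $\Cat_{MU}$. We write $\Def_\cC(R)$ for the space of $E_m$-algebras in $\Cat_R$ equipped with an equivalence between their base change to $MU$ and $\cC$. We define $\Def_f(R)$ in the same way for a map $f$ of $E_m$-algebras. Given a map of $E_m$-algebras $\cC\to\cD$, we write $Z_j(\cC,\cD)$ for the space of its lifts to an $MU$-linear $E_m$-monoidal functor $\cC\to S_j\otimes\cD$. In $Z_j(\cC,\cC)$ the given map is the identity.
\end{definition}

The equivalence of Lemma~\ref{lem:glue} is symmetric monoidal, so $\Def_\cC$ and $\Def_f$ preserve cartesian squares of test algebras. They send $MU$ to a point. The loop space of $\Def_\cC(S_j)$ is the space of automorphisms of $S_j\otimes\cC$ lying over the identity. Every endomorphism over the identity is an automorphism, so by adjunction this loop space is $Z_j(\cC,\cC)$. Now \eqref{eq:S} gives
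\begin{equation}\label{eq:loop}
\Def_\cC(S_j)\simeq\Omega\Def_\cC(S_{j+1})\simeq Z_{j+1}(\cC,\cC).
\end{equation}
Explicitly, a lift $\varphi$ corresponds to the fiber product $\cC\times_{S_{j+1}\otimes\cC}\cC$ of $\varphi$ and the trivial lift. Combining \eqref{eq:R} and \eqref{eq:loop}, we obtain the following.

\begin{proposition}\label{prop:obstruct}
For each $w\ge1$ there is a fiber sequence
\[ \Def_\cC(R_w)\to\Def_\cC(R_{w-1})\to Z_{wd+2}(\cC,\cC). \]
In particular, if $Z_j(\cC,\cC)$ is connected for all even $j$, then every deformation over $R_{w-1}$ lifts to $R_w$.
\end{proposition}

We end the section with the invariant that we want to prescribe.

\begin{definition}
Let $X$ be an object of an $R$-linear $E_m$-monoidal category. The binary operations give a map from $\Conf_2(\R^m)\simeq S^{d+1}$ to the space of objects, based at $X\otimes X$. Its adjoint is a map from $S^d$ to the automorphisms of $X\otimes X$. Subtracting the identity gives the {\bf infinitesimal braiding} $t_X\in\pi_d\End(X\otimes X)$.
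\end{definition}

\section{The $E_m$-Cells of the Groupoid of Finite Sets}\label{sec:cells}

This section contains the two facts on which the proof of Theorem~\ref{thm:hecke} rests. The first says that $\Fin$ is built, as an $E_m$-space, from cells modeled on complex representations.

Straightening identifies $E_m$-spaces over $\Fin$ with $E_m$-algebras in the category of functors from $\Fin$ to spaces, under Day convolution \cite{Ra}. We call the value $Y(k)$ of such a functor on a set with $k$ elements its part of {\bf weight} $k$. The $E_m$-space $\Fin$ itself corresponds to the terminal algebra. It is obtained by freely adjoining a unit to the nonunital algebra $P$ that is a point in each positive weight. So the space of $E_m$-sections of $Y$ is the space $\Map(P,Y)$ of nonunital algebra maps, and only positive weights matter. Forgetting the weights above $k$ is compatible with Day convolution, and
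\[ \Map(P,Y)=\lim_k\Map^{\le k}(P,Y), \]
where $\Map^{\le k}$ denotes maps of the algebras so truncated.

\begin{lemma}\label{lem:cells}
There are $\Sigma_k$-spaces $L_k$ with the following properties.
\begin{enumerate}
\item A point of $\Map^{\le k-1}(P,Y)$ determines a $\Sigma_k$-map $L_k\to Y(k)$. The fiber of $\Map^{\le k}(P,Y)$ over this point is the space of equivariant extensions of that map along $L_k\to *$.
\item $L_1=\emptyset$ and $L_2=\Conf_2(\R^m)$.
\item The cofiber of $\Sigma^\infty_+L_k\to\Sigma^\infty_+*$ is $\Sigma^{-m}(S^m)^{\wedge k}$, with $\Sigma_k$ permuting the smash factors.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in weights at most $k$, and write $\mathbb F$ for the free nonunital $E_m$-algebra functor. Let $P'$ be the result of forgetting weight $k$ from $P$ and then applying the left adjoint. The counit $P'\to P$ is an equivalence in weights below $k$. We put $L_k=P'(k)$. For $k=1$ the algebra $P'$ is empty, and for $k=2$ it is free on a point of weight one, which gives (2).

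Regard $L_k$ and $*$ as concentrated in weight $k$. Then
\begin{equation}\label{eq:pushout}
P\simeq P'\amalg_{\mathbb FL_k}\mathbb F(*).
\end{equation}
Indeed, filter the pushout by the number of factors from the attached cell, as in \cite[Section 12]{EM} and \cite{GKRW}. A product of the cell with anything else has weight greater than $k$. So the attachment only replaces $P'(k)$ by its pushout along $L_k\to *$. Mapping \eqref{eq:pushout} into $Y$ gives (1).

For (3), let $Q$ be the composite of $\Sigma^\infty_+$ and the derived $E_m$-indecomposables. It preserves colimits, commutes with truncation of weights, and sends $\mathbb FX$ to $\Sigma^\infty_+X$. The algebra $P'$ is a colimit of free algebras on generators of weight below $k$, so $QP'(k)=0$. By \eqref{eq:pushout}, the cofiber in (3) is $QP(k)$.

The $m$-fold suspension of the indecomposables is the reduced $m$-fold bar construction; see \cite{BM}, and \cite[Theorem 13.7]{GKRW} for diagram categories. Now $\Sigma^\infty_+P$ is the augmentation ideal of the free $E_\infty$-algebra on a sphere spectrum $I$ of weight one. On augmented $E_\infty$-algebras the bar construction is the categorical suspension. So the $m$-fold bar construction is the free $E_\infty$-algebra on $\Sigma^mI$, whose part of weight $k$ is $(S^m)^{\wedge k}$ with the permutation action.
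\end{proof}

The second fact is a combination of known results. We write $\T$ for the circle group.

\begin{lemma}\label{lem:even}
Let $G$ be the centralizer of an element of a symmetric group, or a wreath product $\T\wr\Sigma_c$. Then $MU^*(BG)$ is concentrated in even degrees.
\end{lemma}

\begin{proof}
We first check that $BG$ has even Morava $K$-theory at every prime $p$ and every positive height. Hopkins, Kuhn and Ravenel \cite[Theorem E]{HKR} define a class of good finite groups, all with even Morava $K$-theory. It contains the abelian groups, is closed under products and under $H\mapsto H\wr C_p$, and contains each group whose Sylow $p$-subgroup it contains. It therefore contains all finite products of groups $C_r\wr\Sigma_a$, and these include the centralizers. The space $B(\T\wr\Sigma_c)$ is mod $p$ equivalent to the colimit over $e$ of the spaces $B(C_{p^e}\wr\Sigma_c)$, so its Morava $K$-theory is even as well.

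By Ravenel, Wilson and Yagita \cite{RWY}, a space of finite type with even Morava $K$-theories has even $p$-complete Brown--Peterson cohomology, and hence even $MU^\wedge_p$-cohomology. So a class of odd degree in $MU^*(BG)$ vanishes in $MU^\wedge_p$-cohomology for every $p$. The $MU$-cohomology groups of a finite complex are finitely generated, so the class vanishes on every finite skeleton. Finally, Landweber \cite{La} proves that for a compact Lie group $G$, a class in $MU^*(BG)$ that vanishes on all skeleta is zero.
\end{proof}

\section{Higher Hecke Categories}\label{sec:hecke}

We now prove Theorem~\ref{thm:hecke}. Put $\cA=MU[\Fin]$ and $Z_j=Z_j(\cA,\cA)$.

By adjunction, $Z_j$ is the space of $E_m$-monoidal lifts of $\Fin\to\cA$ to $S_j\otimes\cA$. Since $\Fin$ is a groupoid, only the spaces of objects are involved. So $Z_j=\Map(P,F_j)$, where $F_j(k)$ is the fiber of $(S_j\otimes\cA)^\simeq\to\cA^\simeq$ over a set with $k$ elements. The trivial lift provides base points.

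Since $S_j\otimes\cA\simeq\cA\times_{S_{j+1}\otimes\cA}\cA$, we have $F_j\simeq\Omega F_{j+1}$ as algebras. The space $\Omega F_{j+1}(k)$ consists of the automorphisms of an object that lie over its identity. Hence
\[ F_j(k)\simeq\Omega^\infty\Sigma^{j+1}MU[\Sigma_k], \]
where $\Sigma_k$ acts by conjugation. Write $Z_j^{\le k}=\Map^{\le k}(P,F_j)$, and let $\Lambda_{j,k}$ be the fiber of $Z_j^{\le k}\to Z_j^{\le k-1}$ over the base point. By Lemma~\ref{lem:cells}, it is the space of $\Sigma_k$-equivariant maps of spectra
\[ \Sigma^{-m}(S^m)^{\wedge k}\to\Sigma^{j+1}MU[\Sigma_k]. \]
The target is a finite product, over the conjugacy classes $[\sigma]$, of spectra coinduced from the centralizers $C(\sigma)$. Since $m$ is even, $(S^m)^{\wedge k}$ is the sphere of the complex representation $(\mathbb C^{m/2})^k$. The Thom isomorphism gives
\begin{equation}\label{eq:layers}
\pi_i\Lambda_{j,k}\cong\bigoplus_{[\sigma]}MU^{\,j+1-i-m(k-1)}\bigl(BC(\sigma)\bigr).
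\end{equation}

\begin{proposition}\label{prop:connected}
For even $j$, the space $Z_j$ is connected, and $\pi_1Z_j\to\pi_1Z_j^{\le k}$ is surjective for every $k$.
\end{proposition}

\begin{proof}
By \eqref{eq:layers} and Lemma~\ref{lem:even}, $\Lambda_{j,k}$ is connected and has homotopy groups only in odd degrees. By induction on $k$, the same holds for $Z_j^{\le k}$, and $Z_j^{\le k}\to Z_j^{\le k-1}$ is surjective on all homotopy groups. The $\lim^1$ terms therefore vanish, and both statements follow from the Milnor sequence.
\end{proof}

The second statement allows us to choose the first order term.

\begin{proposition}\label{prop:first}
For every $u\in\Z[\Sigma_2]$ there is a deformation of $\cA$ over $R_1$ in which $t_V=\hbar u$.
\end{proposition}

\begin{proof}
By \eqref{eq:loop}, $\Def_\cA(R_1)\simeq Z_{d+1}\simeq\Omega Z_{d+2}$. A point of $\Lambda_{d+1,2}$ is an equivariant map from the unreduced suspension $S^m$ of $L_2$ to
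\[ F_{d+1}(2)=\Omega^\infty\Sigma^mMU[\Sigma_2]. \]
The conjugation action is trivial here. Multiplying the Thom class by $u$ gives a point of $\Lambda_{d+1,2}$ whose underlying nonequivariant map represents $u\in\pi_mF_{d+1}(2)$. By Proposition~\ref{prop:connected} for $j=d+2$, its image in $Z_{d+1}^{\le2}$ lifts to some $\varphi\in Z_{d+1}$. By construction, $\varphi$ is trivialized in weight one.

The corresponding deformation is the fiber product of $\varphi$ and the trivial lift. So its space of objects over a set with $k$ elements is the space of paths in $F_{d+1}(k)$ from the base point to $\varphi(k)$. We may take $V$ to be the constant path in weight one. For $x\in\Conf_2(\R^m)=L_2$, the product of $V$ with itself by the operation $x$ is then a path from the base point to $\varphi(2)$. These paths make up the homotopy that exhibits $\varphi(2)$ as an extension of the constant map $L_2\to F_{d+1}(2)$. In other words, they assemble to the map $S^m\to F_{d+1}(2)$ representing $u$.

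It follows that the map from $\Conf_2(\R^m)$ to this path space represents $\pm u$ in $\pi_{m-1}$. The loop space of the path space is the group of automorphisms of $V\otimes V$ over the identity of $\cA$. It is $\Omega^\infty$ of the ideal $\hbar\,MU[\Sigma_2]$ in $\End(V\otimes V)$. Thus $t_V=\pm\hbar u$, with a sign independent of $u$, and we replace $u$ by $-u$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
Let $\cH_1$ be given by Proposition~\ref{prop:first} with $u=\tau$. By Propositions~\ref{prop:obstruct} and~\ref{prop:connected}, it lifts successively to deformations $\cH_w$. The fiber of $R_w\to R_1$ has no homotopy below degree $2d$, so the maps from the mapping spectra of $\cH_w$ to those of $\cH_1$ are isomorphisms on $\pi_d$. Hence the equation $t_V=\hbar\tau$ holds in $\cH_w$.
\end{proof}

\begin{remark}
The endomorphism spectrum of $V^{\otimes k}$ in $\cH_w$ is a free $R_w$-module on $\Sigma_k$, since this is true after base change to $MU$. Base change along $MU\to H\Z$ turns it into a differential graded ring with homology $(\Z[\hbar]/\hbar^{w+1})[\Sigma_k]$. This ring receives a map from the chains on the loop space of $\Conf_k(\R^m)/\Sigma_k$, just as the Hecke algebra receives a map from the group ring of the braid group.
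\end{remark}

\section{From Finite Sets to Cobordisms}\label{sec:cob}

We turn to Theorem~\ref{thm:cob}. The parity argument does not apply to $MU[\Cob]$, because its mapping spectra involve the $MU$-\emph{homology} of classifying spaces. Instead we use the fact that having a dual is a property of an object.

Recall that a map of spaces is a monomorphism if it is an equivalence onto a union of components. Monomorphisms are preserved by base change and by limits. A map $A\to B$ in an $\infty$-category is an epimorphism if $\Map(B,C)\to\Map(A,C)$ is a monomorphism for all $C$.

\begin{lemma}\label{lem:epi}
The functor $\Fin\to\Cob$ is an epimorphism of $E_m$-monoidal $\infty$-categories.
\end{lemma}

\begin{proof}
Symmetric monoidal functors out of $\Fin$ correspond to objects. By the one-dimensional cobordism hypothesis \cite{Lu,AF}, those out of $\Cob$ correspond to dualizable objects. So our functor is an epimorphism of commutative algebras in $\Cat_\infty$. The same holds for its cartesian powers, which are coproducts of commutative algebras.

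We claim that any epimorphism $A\to B$ of commutative algebras in $\Cat_\infty$ is an epimorphism of $E_1$-algebras. Pushouts of commutative algebras are relative tensor products, so $B\otimes_AB\simeq B$. Hence $B\otimes_AM\simeq M$ for each $B$-module $M$. For any $E_1$-algebra $C$, restriction from $B$-$C$ bimodules to $A$-$C$ bimodules is therefore fully faithful. The space of $E_1$-maps $B\to C$ is the space of $B$-$C$ bimodule structures on the right module $C$ \cite[Section 4.8.5]{HA}, and likewise for $A$. The claim follows.

By Dunn additivity \cite[Theorem 5.1.2.2]{HA}, an $E_m$-algebra is an $E_{m-1}$-algebra in $E_1$-algebras. A map of algebras over an $\infty$-operad is a natural transformation between functors on its category of operators. Writing the space of natural transformations as an end expresses $\Map_{E_m}(B,C)$, naturally in $B$, as a limit of finite products of spaces $\Map_{E_1}(B^{\times r},C)$. By the first two paragraphs, restriction along $\Fin\to\Cob$ is a monomorphism on each of these spaces, and so it is a monomorphism on the limit.
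\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
Put $\cB=MU[\Cob]$, and let $f\colon\cA\to\cB$ be the given functor. We must show that $\Def_f(R_w)\to\Def_\cA(R_w)$ is an equivalence.

By Lemma~\ref{lem:epi} and adjunction, $f$ is an epimorphism of $E_m$-algebras in $\Cat_{MU}$. Mapping into $S_j\otimes\cB$ and into $\cB$ and taking fibers, we see that $Z_j(\cB,\cB)\to Z_j(\cA,\cB)$ is a monomorphism. Therefore so is its base change
\[
\Omega\Def_f(S_j)=Z_j(\cA,\cA)\times_{Z_j(\cA,\cB)}Z_j(\cB,\cB)\longrightarrow Z_j(\cA,\cA)=\Omega\Def_\cA(S_j).
\]
A monomorphism induces an equivalence of loop spaces. By \eqref{eq:S}, both deformation functors satisfy $\Def(S_j)\simeq\Omega^2\Def(S_{j+2})$. So $\Def_f(S_j)\to\Def_\cA(S_j)$ is an equivalence for all $j\ge1$. The result follows by induction on $w$, using \eqref{eq:R}.
\end{proof}

We write $\cH_w\to\cB_w$ for the extension of the deformation in Theorem~\ref{thm:hecke}, and we continue to write $V$ for the image of $V$. The equation $t_V=\hbar\tau$ holds in $\cB_w$. The homotopy category of $\cB_w$ is that of $\cB$, namely the oriented Brauer category over $\Z[N]$, where $N$ is the class of a circle. Duals are detected in the homotopy category, so every object of $\cB_w$ is dualizable.

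\section{From Cobordisms to Cohomology Classes}\label{sec:classes}

We use the tangle hypothesis in the following form, proved by Ayala and Francis \cite{AF}. There is an $E_m$-monoidal Segal space $\mathrm{Bord}_1^{\mathrm{fr}}(\R^m)$ whose objects are framed configurations in $\R^m$ and whose morphisms are tangles in $\R^m\times[0,1]$ with a nullhomotopy of the Gauss map. For every object $X$ of an $E_m$-monoidal $\infty$-category with duals, there is an $E_m$-monoidal functor from $\mathrm{Bord}_1^{\mathrm{fr}}(\R^m)$ that sends the standard point to $X$. The endomorphisms of the point that consist of a single arc form the space $\Kb_n$, and composition is concatenation.

Fix $k$ and $w$. We apply this to $X=V^{\otimes k}$ in $\cB_w$, and we put $M=\End(X)$. We obtain a multiplicative map
\[ J\colon\Sigma^\infty_+\Kb_n\to M,\qquad\text{with}\quad\pi_0M=\Z[N][\Sigma_k]. \]
The fundamental class of $(S^d)^r$ is the Hurewicz image of the smash product of the reduced generators of $\pi_d\Sigma^\infty_+S^d$. We use this to regard each $\bar z_D$ as a stable homotopy class.

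\begin{proposition}\label{prop:value}
There is a sign $\epsilon$ such that $J_*\bar z_D=(\epsilon\hbar)^rW_k(D)$ in $\pi_{rd}M$ for every diagram $D$ of order $r$.
\end{proposition}

\begin{proof}
We first compute $t_X$. The space $\Conf_{2k}(\R^m)$ is $(m-2)$-connected, so its $\pi_{m-1}$ is its $H_{m-1}$. This group is free on the classes in which one point orbits another, and the coordinates of a class are the degrees of the directions between pairs of points. The map $\Conf_2(\R^m)\to\Conf_{2k}(\R^m)$ that replaces each point by a cluster of $k$ points has degree one for pairs in different clusters and degree zero for the others. Each orbit class acts on $V^{\otimes2k}$ as $t_V$ on the corresponding factors. Hence
\[ t_X=\hbar\,\omega,\qquad\omega=\sum_{1\le a,b\le k}\tau_{a,k+b}, \]
where $\tau_{a,k+b}$ transposes the indicated factors.

Now choose the immersion in Construction~\ref{con:cycles} so that its double points lie at distinct heights, with both branches ascending at each. Then $\bar f_D$ is a composite of constant tangles and of $r$ families of braids on two strands, each tensored with identities. A braid has a canonical framing, as its tangents lie in an open hemisphere. This framing extends over the disc of immersions, so it is the one used to define $\bar f_D$.

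In one of these families of braids, the difference of the two strands runs from a vector $-y$ to $y$ in $\R^m\setminus0$, passing the origin in the direction given by the parameter in $S^d$. These paths are the meridians of $S^{m-1}\simeq\Conf_2(\R^m)$. So the family is the composite of a fixed crossing and a family of loops whose adjoint has degree $\epsilon=\pm1$. The sign is the same at every double point, because the orientation of $S^d$ does not depend on the order of the branches. The reduced class of the family is therefore sent to the composite of $\epsilon\hbar\omega$ and the symmetry of $X\otimes X$.

Composition and tensor product are bilinear over $\pi_*R_w$, and $\hbar$ has even degree. So $J_*\bar z_D$ is $(\epsilon\hbar)^r$ times a composite in the Brauer category. That composite is obtained by taking $k$ parallel copies of the immersed line and inserting $\omega$ at each double point. Each term of $\omega$ chooses one copy of each branch and exchanges their outgoing ends. This is the sum in Definition~\ref{def:weights}.
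\end{proof}

It remains to extract coefficients from $M$, and here we use evenness a second time.

\begin{lemma}\label{lem:functional}
For each $\sigma\in\Sigma_k$ and $c\ge0$, there is a map of $R_w$-modules $\lambda\colon M\to R_w$ whose effect on $\pi_0$ is to take the coefficient of $N^c\sigma$.
\end{lemma}

\begin{proof}
The orientation preserving diffeomorphisms of a circle form a group equivalent to $\T$, and those of an interval form a contractible group. Therefore
\[ M_0=MU\otimes_{R_w}M\simeq\bigoplus_{\sigma\in\Sigma_k}\ \bigoplus_{c\ge0}MU\wedge B(\T\wr\Sigma_c)_+. \]
Project to the summand indexed by $(\sigma,c)$, and collapse the classifying space to a point. This gives an $R_w$-linear map $M\to MU$ with the required effect on $\pi_0$. The fiber of
\[ \Hom_{R_w}(M,R_w)\to\Hom_{R_w}(M,MU) \]
has a finite filtration with quotients $\Hom_{MU}(M_0,\Sigma^{id}MU)$ for $1\le i\le w$. By Lemma~\ref{lem:even}, these have homotopy only in even degrees. So $\pi_{-1}$ of the fiber vanishes, and the map lifts.
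\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\sigma$ and $c$, and choose $\lambda$ as in Lemma~\ref{lem:functional}. Consider the composite
\[ \Sigma^\infty_+\Kb_n\xrightarrow{\ J\ }M\xrightarrow{\ \lambda\ }R_w\longrightarrow\Sigma^{wd}MU, \]
where the last map is $\epsilon^w$ times the projection to the top grading. It is a class in $MU^{wd}(\Kb_n)$. Let $\bar h_{\sigma,c}$ be its image in integral cohomology, and let $h_{\sigma,c}=s^*\bar h_{\sigma,c}$.

Let $D$ have order $w$. By Proposition~\ref{prop:value} and the linearity of $\lambda$, the integer $\langle\bar h_{\sigma,c},\bar z_D\rangle$ is the coefficient of $N^c\sigma$ in $W_k(D)$. The integer $\langle h_{\sigma,c},z_D\rangle$ can be computed rationally, where homology and stable homotopy agree. Since $J$ is multiplicative, Propositions~\ref{prop:deframe} and~\ref{prop:value} give
\[ J_*s_*z_D=(\epsilon\hbar)^wW'_k(D)\quad\text{in }\pi_{wd}M\otimes\Q. \]
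So $\langle h_{\sigma,c},z_D\rangle$ is the coefficient of $N^c\sigma$ in $W'_k(D)$.

Only finitely many monomials $N^c\sigma$ occur in order $w$. Summing $h_{\sigma,c}\otimes N^c\sigma$ and $\bar h_{\sigma,c}\otimes N^c\sigma$ over them gives $h$ and $\bar h$.
\end{proof}

\begin{corollary}
For odd $n\ge5$ and every chord diagram $D$, the class $\bar z_D$ generates an infinite cyclic direct summand of $H_*(\Kb_n;\Z)$. The same holds for $z_D$ in $H_*(K_n;\Z)$ whenever the coefficients of the elements $W'_k(D)$, for $k\ge1$, have greatest common divisor one.
\end{corollary}

\begin{proof}
In both cases Theorem~\ref{thm:main} provides an integral class taking the value $1$ on the given cycle. In the first case we use the coefficient of $N^{c(D)}$ for $k=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} D. Ayala and J. Francis, \emph{The tangle hypothesis: dimension 1}, arXiv:2410.23965.

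\bibitem{BN} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995).

\bibitem{BM} M. Basterra and M. A. Mandell, \emph{Homology of $E_n$ ring spectra and iterated $THH$}, Algebr. Geom. Topol. 11 (2011).

\bibitem{BH} P. Boavida de Brito and G. Horel, \emph{Galois symmetries of knot spaces}, Compos. Math. 157 (2021).

\bibitem{Bu} R. Budney, \emph{A family of embedding spaces}, Geom. Topol. Monogr. 13 (2008).

\bibitem{CPTVV} D. Calaque, T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, \emph{Shifted Poisson structures and deformation quantization}, J. Topol. 10 (2017).

\bibitem{CCL} A. Cattaneo, P. Cotta-Ramusino and R. Longoni, \emph{Configuration spaces and Vassiliev classes in any dimension}, Algebr. Geom. Topol. 2 (2002).

\bibitem{CM} S. G. Chadwick and M. A. Mandell, \emph{$E_n$ genera}, Geom. Topol. 19 (2015).

\bibitem{Ch} Y. Chen, \emph{Deformation theory of $\mathbb E_n$-monoidal categories}, arXiv:2602.21431.

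\bibitem{CDM} S. Chmutov, S. Duzhin and J. Mostovoy, \emph{Introduction to Vassiliev Knot Invariants}, Cambridge University Press, 2012.

\bibitem{CFG} K. Costello, J. Francis and O. Gwilliam, \emph{Chern--Simons factorization algebras and knot polynomials}, arXiv:2602.12412.

\bibitem{EM} A. D. Elmendorf and M. A. Mandell, \emph{Rings, modules, and algebras in infinite loop space theory}, Adv. Math. 205 (2006).

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem{GH} D. Gepner and R. Haugseng, \emph{Enriched $\infty$-categories via non-symmetric $\infty$-operads}, Adv. Math. 279 (2015).

\bibitem{HW} J. Hahn and D. Wilson, \emph{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. 196 (2022).

\bibitem{HKTY} K. Honda, R. Krutowski, Y. Tian and T. Yuan, \emph{Morse theory of loop spaces and Hecke algebras}, arXiv:2503.07543.

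\bibitem{HKR} M. J. Hopkins, N. J. Kuhn and D. C. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000).

\bibitem{Ko} R. Koytcheff, \emph{Bott--Taubes--Vassiliev cohomology classes by cut-and-paste topology}, arXiv:1512.06654.

\bibitem{LTV} P. Lambrechts, V. Turchin and I. Voli\'c, \emph{The rational homology of spaces of long knots in codimension $>2$}, Geom. Topol. 14 (2010).

\bibitem{La} P. S. Landweber, \emph{Elements of infinite filtration in complex cobordism}, Math. Scand. 30 (1972).

\bibitem{Lu} J. Lurie, \emph{On the classification of topological field theories}, Current Developments in Mathematics 2008, International Press, 2009.

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{SAG} J. Lurie, \emph{Spectral Algebraic Geometry}, 2018.

\bibitem{MS} A. Marino and P. Salvatore, \emph{Non collapse of the Sinha spectral sequence for knots in $\R^3$}, arXiv:2504.16785.

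\bibitem{Ra} M. Ramzi, \emph{A monoidal Grothendieck construction for $\infty$-categories}, arXiv:2209.12569.

\bibitem{RWY} D. C. Ravenel, W. S. Wilson and N. Yagita, \emph{Brown--Peterson cohomology from Morava $K$-theory}, $K$-Theory 15 (1998).

\bibitem{Sa} P. Salvatore, \emph{Planar non-formality of the little discs operad in characteristic two}, arXiv:1807.11671.

\bibitem{Si} D. Sinha, \emph{Operads and knot spaces}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Tu} V. Tourtchine, \emph{On the homology of the spaces of long knots}, arXiv:math/0105140.

\bibitem{Va} V. A. Vassiliev, \emph{Complements of Discriminants of Smooth Maps: Topology and Applications}, American Mathematical Society, 1994.

\end{thebibliography}

\end{document}
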